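\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\pf}{\noindent{\sc proof}: }
\newcommand{\eop}{\hfill$\square$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}

\begin{document}

\title{Lattice Deformations and Convex Aperiodic Monotiles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\footnotesize
\begin{flushright}
\dots\ the one so like the other\\
As could not be distinguish'd but by names.\\
- W. Shakespeare
\end{flushright}}

\begin{abstract}
In every sufficiently large dimension $n$ there is a convex polytope which tiles $\RR^n$ by congruent copies, but none of whose tilings has any symmetry other than the identity. It is the Voronoi cell of a slightly deformed lattice. The same construction shows that no algorithm decides whether a convex polytope tiles space. Some of the tilings are described by regular model sets with a profinite internal space.
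\end{abstract}

\section{Introduction}

Aperiodic order may be imposed by a global recipe, or it may be forced by the way in which pieces fit together. For structures living on a lattice, the global recipes are well understood. Lee and Moody \cite{LM} gave criteria for a partition of a lattice to consist of regular model sets, and applied them to the sphinx and to the chair tilings of all dimensions. The converse passage, from pure point diffraction to model sets, followed in \cite{LMS}. It is much less clear how simple a piece can be and still force order of this kind.

Our subject is the case of a single {\em convex} piece, with no markings and no matching rules. The main result (Theorem \ref{main}) turns any set of Wang tiles into a convex polytope which tiles space if and only if the Wang tiles tile the plane. If the Wang tiles are aperiodic, every tiling by the polytope has trivial symmetry group. Thus convex, strongly aperiodic monotiles exist in all large dimensions (Corollary \ref{einstein}), and the tiling problem for one convex polytope is undecidable (Corollary \ref{undec}). Here {\em strongly aperiodic} means that tilings exist and none has a symmetry of infinite order. In the last section the total index criterion of \cite{LM} is used to find model sets among these tilings (Theorem \ref{model}).

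Without convexity there has been rapid progress. Goodman-Strauss \cite{GS} enforced the $n$-dimensional chair structure with two tiles, and the hat \cite{hat} is an aperiodic monotile of the plane. Tsiokos \cite{Ts} has recently presented a strongly aperiodic monotile of $\RR^3$, a chair with bumps and dents. The corresponding question for $n\ge4$ is listed as open in \cite{Ka}. Both the hat and the tile of \cite{Ts} admit tilings with non-trivial finite symmetry groups, and \cite{CGGL} asks for a monotile without these. Tiles which tile by translations, but never with a full lattice of periods, were found in high dimension by Greenfeld and Tao \cite{GT} and then in dimension three \cite{OA}. Demaine and Langerman \cite{DL} proved that tiling by one polycube is undecidable. None of these tiles is convex.

For one convex tile the known results point the other way. A convex body which tiles by translations has a lattice tiling \cite{Ve,Mc}. By Rao's computer-assisted classification \cite{Rao}, a convex polygon which tiles the plane does so periodically. The closest precedent for our result is the Schmitt--Conway--Danzer biprism \cite{Da}. It is convex, and it has no periodic tiling as long as mirror images are forbidden. However, it has tilings invariant under a screw motion, and it tiles periodically together with its mirror image \cite{ST}. We know of no earlier strongly aperiodic convex monotile in any Euclidean space. For undecidability with several convex prototiles see \cite{convex}.

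A convex tile has no room for bumps and dents, so we store information in the tilt of its facets. We displace the points of a lattice, writing one planar configuration into each of many coordinates of the displacement. Suppose that at every site these configurations show the same list of local patches, and only the order of the list changes. Then all the Voronoi cells are congruent, by permutations of the coordinates. Families with this property exist for any set of Wang tiles (Lemma \ref{balanced}). The idea comes from the zero-knowledge proof of Goldreich, Micali and Wigderson \cite{GMW}: under the six permutations of three colours, every edge of a properly coloured graph looks alike. There remain periods along the coordinates which do the storing. We remove them by letting blocks of coordinates take turns, from layer to layer, at storing and at being tested.

Some other ingredients also have precedents. The turning of layers is suggested by the biprism. Shifted layers with congruent neighbourhoods occur in Engel's sets \cite{Engel}, and Fletcher \cite{Fl} used the orientations of a tile as an alphabet.

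Our dimensions are computable but enormous, and we do not settle the convex problem in $\RR^3$. In the undecidability result the dimension is part of the input.

\section{Definitions and Notation}

A {\em tiling} by a polytope $P$ is a covering of space by isometric images of $P$ with disjoint interiors. Reflections are allowed, and nothing is assumed about how the tiles meet. A {\em ridge} is a face of codimension two. A finite set of Wang tiles is {\em aperiodic} if it tiles the plane and none of its tilings has a non-zero period. Such sets exist, and it is undecidable whether a set of Wang tiles tiles the plane \cite{Be,Ro}.

Let $n\ge4$, let $\Omega$ be a set of $n+1$ indices including $0,1,2$, and take as our copy of $\RR^n$ the hyperplane $V\subset\RR^\Omega$ of vectors with sum zero. For $S\subset\Omega$ let $e_S$ be the orthogonal projection to $V$ of the indicator vector $1_S$, and write $e_i=e_{\{i\}}$. Put
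\[
L=\sum_{i\in\Omega}\ZZ e_i,\qquad \cN=\{e_S\mid \emptyset\ne S\ne\Omega\},\qquad \cN_0=\cN\cup\{0\}.
\]
Thus $L$ is the lattice $A_n^*$, and $e_{\Omega\setminus S}=-e_S$. The {\em coordinates} of $x\in L$ are the integers $x_i:=\langle x,e_i-e_0\rangle$, so that $x_0=0$ and $x=\sum x_ie_i$. The coordinates of the vectors of $\cN_0$ lie in $\{-1,0,1\}$. The group $G=\{\pm1\}\times\Sym(\Omega)$ acts orthogonally on $V$ and preserves $L$ and $\cN$.

The Voronoi cell $\Pi$ of $L$ is the regular permutohedron. We use the following standard facts (see \cite[Ch.~21]{CS}).
\begin{itemize}
\item[(P1)] $\Pi$ is simple. Its facets are the sets $\Pi\cap(\Pi+v)$, $v\in\cN$, and it meets no other cell of the lattice tiling. The facets belonging to $e_S$ and $e_T$ meet in a ridge exactly when one of $S,T$ properly contains the other.
\item[(P2)] $G$ is transitive on the vertices. Call two edges at a vertex {\em linked} if the $2$-face which they span is a hexagon. The $n$ edges at a vertex then form a path, which is reversed by an element of $G$ fixing the vertex.
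\end{itemize}
For $S\subset T$ we have $\langle e_S,e_T\rangle=|S|(n+1-|T|)/(n+1)>0$, so all the dihedral angles of $\Pi$ are obtuse.

By an {\em isomorphism} of polytopes we mean an isomorphism of their face lattices. For simple polytopes it is determined by its effect on one vertex and the edges there. Hence $G$ is the full automorphism group of $\Pi$. Moreover, for two polytopes isomorphic to $\Pi$, any isomorphism between the paths at two vertices extends uniquely to the polytopes.

\section{Tilings by Deformed Permutohedra}

We first show that obtuse angles leave no combinatorial freedom.

\begin{lemma}\label{rigid}
Let $P$ be a convex polytope isomorphic to $\Pi$, with all dihedral angles obtuse. The tiles of any tiling by $P$ can be indexed bijectively as $T_x$, $x\in L$, and given isomorphisms $\theta_x:\Pi+x\to T_x$, so that for $v\in\cN$ the maps $\theta_x$ and $\theta_{x+v}$ agree on the common facet of $\Pi+x$ and $\Pi+x+v$ and on its faces. The pair $(T_0,\theta_0)$ may be chosen arbitrarily, and it determines the rest.
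\end{lemma}
\pf The tiling is locally finite. Call a point of a ridge {\em generic} if every face of a tile through that point has an affine hull containing the ridge. The other points of ridges form a locally finite union of polyhedra of codimension at least three. In the normal plane at a generic point, the tiles appear as sectors with angles in $(\pi/2,\pi]$. The angles sum to $2\pi$, and one of them is less than $\pi$. So there are exactly three sectors, and none has angle $\pi$.

Each facet of a tile overlaps a facet of another tile in dimension $n-1$. If two such facets were different, the relative interior of one would contain a generic point of a ridge of the other, giving an angle $\pi$. So the tiling is facet-to-facet. Each ridge is surrounded by three tiles, any two of which share a facet.

Let $a_1,\dots,a_n$ be the edges of a tile $T$ at a vertex, in the order of the path. Let $T^i$ be the neighbour across the facet through this vertex which omits $a_i$. Its edges at the vertex are the $a_k$, $k\ne i$, and one further edge $f_i$. The tiles $T,T^i,T^j$ surround a ridge, and the facet common to $T^i$ and $T^j$ shows that $f_i=f_j$. Call this edge $f$. The same facet shows that whether $f$ is linked to $a_k$ does not depend on the tile $T^i$, $i\ne k$, in which it is tested.

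In $T^1$, the edge $f$ is linked to just one of $a_2,\dots,a_n$, namely $a_2$ or $a_n$. In $T^n$, it is linked to just one of $a_1,\dots,a_{n-1}$, namely $a_1$ or $a_{n-1}$. Since $n\ge4$, it is linked precisely to $a_1$ and $a_n$. The $n+1$ edges therefore form a cycle. This applies to the lattice tiling as well.

An isomorphism $\theta:\Pi+x\to T$ thus gives an isomorphism of the cycles at corresponding vertices. This in turn gives isomorphisms between all $n+1$ pairs of corresponding tiles there, and they agree on common facets. Since an isomorphism is determined by its restriction to a facet, $\theta$ has a unique continuation across each facet. Continuation around a ridge returns to $\theta$.

In either tiling, a closed path through tiles and facets can be contracted while avoiding the exceptional set of codimension three. So continuation is independent of the path, whichever tiling we start from. It gives mutually inverse maps between the two sets of tiles. \eop

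For $p:\cN_0\to V$ define
\[
P(p)=\{y\in V \mid\ |y|\le |y-v-p(v)+p(0)|\ \mbox{ for all } v\in\cN\}.
\]
With $(\gamma p)(v):=\gamma p(\gamma^{-1}v)$ we have $P(\gamma p)=\gamma P(p)$ for $\gamma\in G$.

\begin{lemma}\label{voronoi}
There is a computable $\delta=\delta(n)>0$ with the following properties.
\begin{itemize}
\item[(i)] If $|p(v)-p(0)|<\delta$ on $\cN$, then $P(p)$ has obtuse dihedral angles, and labelling its facets by $\cN$ gives an isomorphism with $\Pi$.
\item[(ii)] If $f:L\to V$ satisfies $|f(x+v)-f(x)|<\delta$ for all $x\in L$ and $v\in\cN$, then the points $x+f(x)$ form a Delone set with Voronoi cells $x+f(x)+P(f(x+\cdot))$.
\end{itemize}
\end{lemma}
\pf Part (i) holds because $\Pi$ is simple and its angles are strictly obtuse. In (ii) we have $|f(x+z)-f(x)|\le c\delta|z|$ for $z\in L$, where $c$ depends only on $n$. By (P1), $|y|<|y-z|$ for $y\in\Pi$ and $z\in L\setminus\cN_0$. For small $\delta$ these inequalities survive the deformation, and only finitely many $z$ are short enough to need checking. So the vectors of $\cN$ determine each Voronoi cell. The points are uniformly separated and the cells uniformly bounded. All the conditions on $\delta$ are decidable statements about finitely many polynomial inequalities. \eop

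Next we extract linear information from the fact that two cells fit together. Let $x'=x+e_S$, and take four distinct indices $j,s\in S$ and $a,b\notin S$. The points $x+e_j$, $x+e_s$, $x'+e_a$, $x'+e_b$ lie in both $x+\cN$ and $x'+\cN$. For a function $f$ defined at them put
\begin{equation}\label{J}
J(f)=\langle e_j-e_s,\,f(x'+e_a)-f(x'+e_b)\rangle+\langle e_a-e_b,\,f(x+e_j)-f(x+e_s)\rangle .
\end{equation}

\begin{lemma}\label{facet}
Let $f:x+\cN_0\to V$ and $f':x'+\cN_0\to V$ satisfy $J(f)\ne J(f')$. Label the faces of the facet $e_S$ of $P(\varepsilon f(x+\cdot))$, and of the facet $-e_S$ of $P(\varepsilon f'(x'+\cdot))$, by the faces of $(\Pi+x)\cap(\Pi+x')$. For all small $\varepsilon>0$, no isometry between these two facets preserves the labels.
\end{lemma}
\pf Write $\hat z=z+\varepsilon f(z)$. A common neighbour $z$ of $x$ and $x'$ labels a ridge bounding the first facet. Within that facet, its outward normal is the component of $\hat z-\hat x$ perpendicular to $\hat x'-\hat x$.

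Take $z=x+e_j$ and $z=x'+e_a$. With $t=1/|S|$ and $t'=1/|\Omega\setminus S|$, put
\[
\begin{array}{ll}
\nu_j=1_{\{j\}}-t\,1_S, & d_j=f(x+e_j)-(1-t)f(x)-tf(x'),\\[2pt]
\nu_a=1_{\{a\}}-t'\,1_{\Omega\setminus S},\quad & d_a=f(x'+e_a)-(1-t')f(x')-t'f(x).
\end{array}
\]
The two normals are the components of $\nu_j+\varepsilon d_j$ and $\nu_a+\varepsilon d_a$ perpendicular to $\hat x'-\hat x$. The vectors $\nu_j,\nu_a,e_S$ are mutually orthogonal, so the parallel components are $O(\varepsilon)$. The cosine of the angle between the normals is therefore
\[
\varepsilon\,\frac{I_{ja}(f)}{|\nu_j|\,|\nu_a|}+O(\varepsilon^2),\qquad I_{ja}(f):=\langle\nu_j,d_a\rangle+\langle\nu_a,d_j\rangle .
\]
The same formula with $f'$ holds for the second facet. Now $J=I_{ja}-I_{sa}-I_{jb}+I_{sb}$. So one of these four angles differs in the two facets for all small $\varepsilon>0$. \eop

\section{Balanced Families}

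A {\em patch} over an alphabet $A$ is a map $\{-1,0,1\}^2\to A$. A configuration $w:\ZZ^2\to A$ {\em shows} the patch $w(z+\cdot)$ at the site $z$.

\begin{lemma}\label{balanced}
From a set $\cW$ of Wang tiles one can compute an integer $N\ge3$, a finite alphabet $A$, rules on horizontally and vertically adjacent letters, and a list $\pi_1,\dots,\pi_m$ of $m=6N^2$ patches obeying the rules, with the following properties. Let $X$ be the set of configurations obeying the rules.
\begin{itemize}
\item[(i)] Each letter has a {\em position} in $(\ZZ/N)^2$. The rules make it increase by $(1,0)$ to the right and by $(0,1)$ upwards.
\item[(ii)] Each $w\in X$ determines a tiling by $\cW$. If $w$ has a non-zero period, so does this tiling.
\item[(iii)] If $\cW$ tiles the plane, there are $w_1,\dots,w_m\in X$ which, at every site, show the patches $\pi_1,\dots,\pi_m$ in some order.
\item[(iv)] There is a position $q_*$ such that, among the $\mu$ for which $\pi_\mu(0,0)$ has position $q_*$, the pair $(\pi_\mu(0,0),\pi_\mu(1,0))$ determines $\mu$.
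\end{itemize}
\end{lemma}
\pf We begin with a standard passage to the colouring of a periodic graph (compare \cite{Burr}). Tilings by $\cW$ are the solutions of a $\ZZ^2$-periodic system of Boolean clauses, with one variable for each site and tile. The usual reduction of satisfiability to $3$-colouring \cite{GJS} uses a reference triangle, two vertices for each variable, and a finite graph for each clause. We use one reference triangle at each site. Corresponding vertices of adjacent triangles are forced to have the same colour by joining both to the two ends of a new edge.

Draw this graph periodically, with only simple crossings. By \cite{GJS} there is a finite plane graph, with vertices $a,b,a',b'$ in this order on its outer face, such that a colouring of these four extends to a proper $3$-colouring exactly when $a,a'$ agree and $b,b'$ agree. Put a copy at each crossing. The colour of one end of each edge is then relayed through its crossings before being compared with the other end.

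We obtain a periodic plane graph with finitely many orbits of vertices and edges. Its proper $3$-colourings give tilings by $\cW$, and tilings give proper $3$-colourings. In both directions this can be done by a local rule commuting with translations.

Redraw the vertices as small squares and the edges as disjoint rectilinear arcs. Cut each arc inside a horizontal segment and give each half to its endpoint. On a fine enough grid, with $N\times N$ cells per period, we obtain a periodic family of disjoint, finite, edge-connected sets of cells $K_v$, one for each vertex, such that:
\begin{itemize}
\item if $v,v'$ are adjacent, some cell of $K_v$ is horizontally adjacent to a cell of $K_{v'}$;
\item a $3\times3$ square meets at most two of the sets, and if it meets two then their vertices are adjacent.
\end{itemize}
A letter is a position, together with one of the colours $1,2,3$ if that position belongs to some $K_v$. Besides the rule in (i), we require that two adjacent coloured cells have the same colour if and only if they lie in the same $K_v$. The elements of $X$ are then the translates of the pictures of proper colourings. This gives (ii).

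For each position $q$, order the at most two vertices visible in the $3\times3$ square centred at $q$. For each $\kappa\in\Sym\{1,2,3\}$ form the patch in which the first has colour $\kappa(1)$ and the second has colour $\kappa(2)$. These are the $\pi_\mu$, listed with repetitions. Property (iv) holds at the left cell of a horizontal contact.

Given a proper colouring, apply to its picture all six permutations of the colours, and all translations by $\{0,\dots,N-1\}^2$. At any site, each position occurs in six of these configurations. If two vertices are visible there, their colours are different, so each ordered pair of different colours occurs once. If one vertex is visible, each colour occurs twice. This proves (iii). \eop

\section{The Tile}

Fix $\cW$ and the data of Lemma \ref{balanced}, and note that $m\ge54$. Put $R=2m+2$. For any $n\ge7m^3$ we can partition the $n+1$ indices as
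\[
\Omega=\{0,1,2\}\cup Z\cup C\cup\bigcup_{a\in\ZZ/k}B_a ,
\]
where
\[
m\le|Z|<m+m^2,\qquad |C|=m,\qquad |B_a|=m^2,\qquad k\ge3R+4 .
\]
Write $F=\{0,1,2\}\cup Z$. The {\em layer} $h$ is the set $\{x\in L\mid x_1=h\}$.

Certain indices will be called {\em carriers}. A carrier has a {\em role} $r$, a {\em target} $i\in\Omega$, and a {\em number} $\mu\in\{1,\dots,m\}$. Its task is to store the letter $w_\mu(x_i,x_2)$.

The indices of $C$ are carriers in every layer. They have role $0$, target $1$, and the numbers $1,\dots,m$.

For each $h\in\ZZ/k$ choose sets $D_1(h),\dots,D_R(h)$ of $m$ indices as follows. The first is $C$. The next $m+1$ are subsets of $Z$ which cover $Z$ and do not depend on $h$. The last $m$ form a partition of $B_h$. In layer $h$, the indices of $B_{h+3r}$ are carriers of role $r$, for $1\le r\le R$. Their targets and numbers are given by a fixed bijection
\[
B_{h+3r}\longrightarrow D_r(h)\times\{1,\dots,m\}.
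\]
Thus every index other than $0$ and $2$ is a target in some layer.

To keep different kinds of information apart, we first use formal displacements. Let $E$ be the real vector space with basis
\[
\xi_l\ \ (l\in F\setminus\{0\}),\qquad \tau_a\ \ (a\in\ZZ/k),\qquad \zeta_{r,\alpha}\ \ (0\le r\le R,\ \alpha\in A).
\]
Given configurations $w_1,\dots,w_m$, define $u:L\to V\otimes E$ by
\begin{equation}\label{u}
u(x)=\sum_{l\in F\setminus\{0\}}x_l\,(e_l-e_0)\otimes\xi_l+\sum_{j\notin F}e_j\otimes u_j(x).
\end{equation}
Here $u_j(x)$ is the sum of whichever of the following two terms apply:
\[
\begin{array}{ll}
\tau_{a-x_1} & \mbox{if } j\in B_a,\\[2pt]
\zeta_{r,\,w_\mu(x_i,x_2)} & \mbox{if $j$ has role $r$, target $i$ and number $\mu$ in layer $x_1$.}
\end{array}
\]
For $x\in\cN_0$ the formula makes sense with the patches $\pi_\mu$ in place of the $w_\mu$. Call the resulting function $u^*:\cN_0\to V\otimes E$. It is defined whether or not $\cW$ tiles the plane.

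The expressions (\ref{J}), evaluated on the functions $\gamma u^*$ centred at $x$ or at $x'$, take finitely many values in $E$ as $\gamma\in G$, $S$ and the four indices vary. Choose a rational linear form $\lambda:E\to\RR$ which is injective on these values. It also maps $V\otimes E$ to $V$. Then choose a rational $\varepsilon>0$ so small that Lemma \ref{voronoi}(i) applies to $\varepsilon\lambda u^*$, and that the conclusion of Lemma \ref{facet} holds in each of the finitely many instances formed from the functions $\lambda\gamma u^*$. These conditions are decidable, so $\varepsilon$ can be found by search. Our tile is
\[
P:=P(\varepsilon\lambda u^*).
\]

It is a convex polytope with rational vertices in $V$, as close to $\Pi$ as we please. The block $B_{3R+2}$ contains no carrier or target of the layers $-1,0,1$. A transposition inside this block therefore preserves $u^*$, so $P$ has a mirror symmetry. Hence it makes no difference whether reflected copies are allowed.

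\begin{lemma}\label{exist}
Let $w_1,\dots,w_m$ be as in Lemma \ref{balanced}(iii). Then all the Voronoi cells of $\{x+\varepsilon\lambda u(x)\mid x\in L\}$ are congruent to $P$.
\end{lemma}
\pf Fix $x$ and put $h=x_1$. We construct a permutation $\sigma$ which fixes $F$ pointwise, preserves $C$, and maps each $B_a$ to $B_{a+h}$. Only the layers $d=-1,0,1$ enter into $u^*$, and the blocks $B_{d+3r}$, $0\le r\le R$, are all different. So the following choices do not conflict.

On $C$, send the carrier numbered $\mu$ to one whose configuration shows $\pi_\mu$ at $(x_1,x_2)$. By Lemma \ref{balanced}(iii) this can be done bijectively. On $B_d$, map each part $D_r(d)$ onto $D_r(h+d)$. We now have $\sigma D_r(d)=D_r(h+d)$ for every $r\ge1$.

For $r\ge1$ and $i\in D_r(d)$, there are $m$ carriers in $B_{d+3r}$ with target $i$ in layer $d$. Map them to the $m$ carriers in $B_{h+d+3r}$ with target $\sigma i$ in layer $h+d$. Again we arrange that the one numbered $\mu$ goes to one whose configuration shows $\pi_\mu$ at $(x_{\sigma i},x_2)$. On the remaining blocks the choice is arbitrary.

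By construction $u_{\sigma j}(x+\sigma v)=u^*_j(v)$ for $j\notin F$ and $v\in\cN_0$. The first sum in (\ref{u}) is linear and commutes with $\sigma$. So $u(x+\cdot)$ and $\sigma u^*$ differ by a constant on $\cN_0$. By Lemma \ref{voronoi}(ii), the cell belonging to $x$ is a translate of $\sigma P$. \eop

\section{Aperiodicity}

Now take an arbitrary tiling by $P$ and index it by Lemma \ref{rigid}. Comparing $\theta_x$ with an isometry $P\to T_x$ gives an element $\gamma_x=\eta_x\sigma_x$ of $G$, where $\eta_x=\pm1$ and $\sigma_x\in\Sym(\Omega)$. The tile $T_x$, with its faces labelled by $\theta_x$, is congruent to the labelled polytope $P(\varepsilon\lambda\gamma_xu^*)$. Since $P$ has symmetries there may be several {\em permissible} $\gamma_x$, and we choose one for each $x$.

We call
\[
u^x(x+v):=\gamma_xu^*(\gamma_x^{-1}v),\qquad v\in\cN_0,
\]
the {\em report} of $T_x$, and we write $u^x_j$ for its components as in (\ref{u}). A report has its own carriers and targets, the images under $\sigma_x$ of those of $u^*$. It assigns a patch $\pi_\mu$ to each carrier. Lemma \ref{facet} and the choice of $\lambda$ and $\varepsilon$ give
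\begin{equation}\label{agree}
J(u^x)=J(u^{x'})\ \mbox{ in } E,\qquad x'=x+e_S,
\end{equation}
for all distinct $j,s\in S$ and $a,b\notin S$.

\begin{lemma}\label{decode}
Suppose that (i) below holds for one $x$, as we may arrange by taking $\gamma_0=1$. Then:
\begin{itemize}
\item[(i)] For every $x$ we have $\eta_x=1$, and $\sigma_x$ fixes $F$ pointwise, preserves $C$, and maps each $B_a$ to $B_{a+x_1}$.
\item[(ii)] All the tiles of layer $h$ report the same target for a carrier $j\in B_{h+3r}$, $1\le r\le R$.
\item[(iii)] Let $j\in C$ and let $x$ range over $L$, or let $j\in B_{h+3r}$ and let $x$ range over layer $h$. Let $i$ be the target of $j$. There is $w\in X$ such that the patch $\pi$ reported for $j$ by $T_x$ satisfies
\[
\pi(0,0)=w(x_i,x_2),\qquad \pi(1,0)=w(x_i+1,x_2).
\]
\end{itemize}
\end{lemma}
\pf {\em Step 1: the indices of $F$.} Fix $l\in F\setminus\{0\}$ and put $\rho_x=\sigma_x(e_l-e_0)$. The coefficient of $\xi_l$ in $u^x(x+v)$ is $\langle v,\rho_x\rangle\rho_x$. Fix $a,b$. The coefficient of $\xi_l$ in $J(u^x)$ is twice
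\[
q_{js}(x):=\langle e_j-e_s,\rho_x\rangle\,\langle e_a-e_b,\rho_x\rangle .
\]
By (\ref{agree}) with $S=\{j,s\}$ and $S=\{j,s,t\}$, the function $q_{js}$ is invariant under translation by $e_j+e_s$, and by $e_t$ for any fifth index $t$.

We have $q_{js}+q_{st}=q_{jt}$, and $q_{jt}$ is invariant under $e_s$. Hence
\[
q_{js}(x+e_s)-q_{js}(x)=q_{st}(x)-q_{st}(x+e_s).
\]
The left side is invariant under $e_j+e_s$, and the right side under $e_j$. So both are invariant under $e_s$. Since $q_{js}$ is bounded, both vanish. Thus $q_{js}$ is invariant under $e_s$ and $e_j$. Exchanging the two pairs of indices gives invariance under $e_a$ and $e_b$, so $q_{js}$ is constant.

The product defining $q_{js}(x)$ is non-zero exactly when one of $\sigma_xl,\sigma_x0$ lies in $\{j,s\}$ and the other in $\{a,b\}$. Hence the pair $\{\sigma_xl,\sigma_x0\}$ is independent of $x$. This holds for each $l$, so every $\sigma_x$ fixes $F$ pointwise.

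\smallskip
From now on we discard the symbols $\xi_l$. Call $S$ {\em good} if it contains an element $s$ of $Z$ and omits at least four elements of $Z$. No report has a $\tau$ or a $\zeta$ in a component indexed by $F$. So for good $S$, (\ref{agree}) becomes
\begin{equation}\label{read}
u^x_j(x'+e_a)-u^x_j(x'+e_b)=u^{x'}_j(x'+e_a)-u^{x'}_j(x'+e_b)
\end{equation}
whenever $j\in S\setminus F$ and $a,b\in F\setminus S$. We always take $b\in Z$.

There are enough good sets, in the following sense. Let $j\notin F$.
\begin{itemize}
\item[(G1)] If $K$ is a set of one to four indices other than $j$, the vectors $e_S$ with $S$ good, $j\in S$ and $S\cap K=\emptyset$ generate the lattice of all $x$ whose coordinates indexed by $K$ are equal.
\item[(G2)] If $a\notin\{0,1,j\}$, the vectors $e_S$ in layer $0$ with $S$ good, $j\in S$ and $a\notin S$ generate layer $0$.
\end{itemize}
Indeed, the sets $\{j,s\}$ and $\{j,s,t\}$ with $s\in Z\setminus K$ yield every $e_t$ with $t\notin K$, which proves (G1). For (G2), take $K=\{0,1,a\}$ and add a set $\{0,1,j,s\}$.

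\smallskip
{\em Step 2: the set $C$ and the sign.} Take $a=2$ in (\ref{read}). Letters with different positions are different. So a symbol $\zeta_{0,\alpha}$ occurs on the left exactly when $j\in\sigma_xC$, and on the right exactly when $j\in\sigma_{x'}C$. By (G1) with $K=\{2\}$, we have $\sigma_xC=C$ for all $x$.

Now let $j\in C$ and $0,2\notin S$. Add the equations (\ref{read}) for $a=0$ and $a=2$. The left side becomes
\[
\eta_x(\zeta_{0,\alpha}+\zeta_{0,\alpha'}-2\zeta_{0,\alpha''}),
\]
with three letters of different positions. The right side has the same form with $\eta_{x'}$. Hence $\eta_x=\eta_{x'}$. The same holds when $0,1\notin S$. The two lattices given by (G1) together generate $L$, so $\eta_x=1$ everywhere.

\smallskip
{\em Step 3: the blocks.} For $j\notin F\cup C$ define $c(x)\in\ZZ/k$ by $j\in\sigma_xB_{c(x)}$. Take $a=1$ in (\ref{read}). The part in the symbols $\tau$ has the form $\tau_{c-1}-\tau_c$. On the left $c=c(x)-(x_1'-x_1)$, and on the right $c=c(x')$. By (G1) with $K=\{1\}$, the sum $c(x)+x_1$ is constant. This finishes (i).

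\smallskip
{\em Step 4: the targets.} Let $j\in B_{h+3r}$. The target reported for $j$ by a tile of layer $h$ lies in $C\cup Z\cup B_h$. Fix an index $i$ in this set. Let $x$ and $x'=x+e_S$ lie in layer $h$, with $S$ good, $j\in S$ and $i\notin S$. Choose $b\in Z\setminus S$ different from $i$ and from the targets reported for $j$ by $T_x$ and $T_{x'}$.

Apply (\ref{agree}) with $a=i$, and keep only the symbols $\zeta_{r,\alpha}$. In both reports these occur only in components indexed by $B_{h+3r+d}$, $|d|\le1$. These blocks contain none of $i,b,s$. What remains of $J(u^x)$ is therefore the part of
\[
u^x_j(x'+e_i)-u^x_j(x'+e_b)
\]
in these symbols, and likewise for $u^{x'}$. It is non-zero exactly when the reported target is $i$. By (G2), either every tile of the layer reports the target $i$ or none does. This proves (ii).

\smallskip
{\em Step 5: the letters.} Let $j$ and $i$ be as in (iii), and let $W(x)$ be the central letter of the patch reported for $j$ by $T_x$. Let $S$ be good, with $j\in S$ and $2\notin S$. If $j\notin C$, require also that $e_S$ lie in layer $0$.

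Use (\ref{read}) with $a=2$ and $b\ne i$. Each side is a difference of two distinct symbols, and the one subtracted records the letter reported at $x'$. So $W(x')$ is the letter which $T_x$ reports at $x'$.

By (G1) with $K=\{0,1,2,i\}$, it follows that $W(x)=w(x_i,x_2)$ for some $w:\ZZ^2\to A$. A set with $S\cap\{0,2,i\}=\{i\}$ moves $(x_i,x_2)$ by $(1,0)$. One with $S\cap\{0,2,i\}=\{0,i\}$ moves it by $(0,-1)$. Hence every adjacent pair of letters of $w$ occurs in a reported patch, and so $w\in X$. The first of these moves also gives the formula for $\pi(1,0)$. \eop

{\bf Remark}: The lemma holds for every permissible choice of the $\gamma_x$. If we change the choice at one tile, the hypothesis still holds at the others. The targets and the configurations $w$ are also determined by the other tiles. So every permissible $\gamma_x$ satisfies (i), and reports the same targets and central letters for the carriers of its layer.

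\begin{theorem}\label{main}
From a finite set $\cW$ of Wang tiles one can compute an integer $n_0$ and, for each $n\ge n_0$, a convex $n$-dimensional polytope $P$ for which the following are equivalent.
\begin{itemize}
\item[(i)] $\cW$ tiles the plane.
\item[(ii)] There is a Delone set in $\RR^n$ all of whose Voronoi cells are congruent to $P$.
\item[(iii)] $P$ tiles $\RR^n$.
\end{itemize}
Every tiling by $P$ is facet-to-facet. If $\cW$ is aperiodic, the only isometry preserving a tiling by $P$ is the identity.
\end{theorem}
\pf Take $n_0=7m^3$ and the polytope of Section 5. Lemma \ref{exist} gives (i) $\Rightarrow$ (ii), and (ii) $\Rightarrow$ (iii) is clear. If (iii) holds, then $X\ne\emptyset$ by Lemma \ref{decode}, and (i) follows from Lemma \ref{balanced}(ii). The tilings are facet-to-facet by Lemma \ref{rigid}.

Let $\cW$ be aperiodic, so that no element of $X$ has a non-zero period. Let $\phi$ be a symmetry of a tiling. By the uniqueness in Lemma \ref{rigid}, there is $g\in L\rtimes G$ with $\phi T_x=T_{gx}$ and $\phi\theta_x=\theta_{gx}g$ for all $x$. If $\sigma$ is the linear part of $g$, then $\sigma\gamma_x$ is permissible at $gx$. By the Remark, $\sigma$ is a permutation which fixes $F$ pointwise and preserves $C$. Moreover, if $j$ is a carrier with target $i$ at $x$, then $\sigma j$ is a carrier with target $\sigma i$ at $gx$, with the same role and central letter.

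Some positive power of $g$ is a translation by a vector $t\in L$. The configuration of any carrier in $C$ has period $(t_1,t_2)$, so $t_1=t_2=0$. Thus $t$ preserves each layer. Every index $i\notin\{0,1,2\}$ is a target in some layer, and the corresponding configuration has period $(t_i,0)$. Hence $t=0$, and $g$ has finite order. It follows that $(gx)_i=x_i$ for every index $i$ fixed by $\sigma$, since $g$ can only add a constant to such a coordinate.

Two different carriers with the same role and target, in the same layer, have different configurations. For otherwise choose $x$ at which their common configuration has position $q_*$. By Lemmas \ref{decode}(iii) and \ref{balanced}(iv), the report of $T_x$ would give them the same number, contrary to the definition of $u^*$. The same argument applies to two carriers in $C$.

Since $g$ preserves $x_1$ and $x_2$, the carriers $j\in C$ and $\sigma j$ have the same configuration. So $\sigma$ fixes $C$ pointwise, and $g$ preserves the coordinates indexed by $C$. In layer $h$ the carriers $j\in B_{h+3}$ have their targets in $C$. Again $j$ and $\sigma j$ have the same role, target and configuration, so $\sigma j=j$. As $h$ varies this covers every block. Hence $\sigma=1$ and $g=1$. Thus $\phi$ fixes every vertex of $T_0$, and is the identity. \eop

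Applying the theorem to one aperiodic set of Wang tiles, we obtain:

\begin{coro}\label{einstein}
For every sufficiently large $n$ there is a convex polytope which tiles $\RR^n$, and all of whose tilings have trivial symmetry group. It may be taken mirror symmetric and arbitrarily close to the regular permutohedron.
\end{coro}

Berger's theorem \cite{Be} gives:

\begin{coro}\label{undec}
No algorithm decides, given $n$ and a convex polytope with rational vertices in the hyperplane $V\subset\RR^{n+1}$, whether $V$ can be tiled by congruent copies of it.
\end{coro}

\section{Model Sets}

Let $Q$ be multiplication by an integer greater than $1$, and let $\overline L$ be the inverse limit of the groups $L/Q^tL$. Following \cite{LM}, a set $U\subset L$ is a {\em regular weak model set} if $U=W\cap L$ for some $W\subset\overline L$ whose boundary has Haar measure zero. If $W$ has interior points, then $U$ is a {\em regular model set}, and it is pure point diffractive \cite{Sch}. Otherwise $U$ has density zero.

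The {\em total index} of $U$ is the sum of the densities of the maximal cosets $x+Q^tL$ contained in $U$. By \cite[Theorem 4]{LM}, finitely many disjoint non-empty subsets of $L$ whose total indices add up to $1$ are regular weak model sets.

We take for $\cW$ the aperiodic set of Robinson \cite{Ro}. It has a tiling with the following property: for every $t\ge1$, outside one residue class of rows and one of columns modulo $2^t$, the tiling has period $2^{t+1}$ in both directions.

\begin{theorem}\label{model}
Let $P$ be the polytope obtained from Robinson's tiles, and let $Q=2kN$. There are a linear automorphism $M$ of $V$, congruent copies $P_1,\dots,P_s$ of $P$, and a partition $L=U_1\cup\dots\cup U_s$ into regular weak model sets, such that
\[
\{P_\ell+Mx\mid 1\le \ell\le s,\ x\in U_\ell\}
\]
is a tiling. Each $U_\ell$ of positive density is a regular model set and is pure point diffractive.
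\end{theorem}
\pf Construct $w_1,\dots,w_m$ from the Robinson tiling just described, by the local rule in the proof of Lemma \ref{balanced}. Take the Voronoi tiling of Lemma \ref{exist}. Let $M$ be the identity plus $\varepsilon\lambda$ applied to the first sum in (\ref{u}). It is invertible, since $ML$ lies within a bounded distance of a Delone set.

Partition $L$ according to the values $u_j(x+v)$, for $j\notin F$ and $v\in\cN_0$. There are finitely many classes $U_\ell$, and for $x\in U_\ell$ the tile has the form $P_\ell+Mx$.

The class of $x$ is determined by $x$ modulo $kNL$ and by the Robinson tiles within a bounded distance of the points $(x_i,x_2)/N$. It is therefore constant on $x+Q^{t+1}L$, unless some coordinate $x_i$, $i\ne0$, lies within a bounded distance of one of two residue classes modulo $2^tN$. The exceptional points have density $O(2^{-t})$. So the total indices of the $U_\ell$ add up to $1$, and the criterion applies. \eop

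Theorem \ref{model} concerns particular tilings. In (\ref{u}) the carriers of different layers may use unrelated balanced families, and we do not assert that every tiling by $P$ is pure point diffractive.

\end{document}
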